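# Deterministic counting from coupling independence, without a degree bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Feng, Guo, Zhang and Zou proved that coupling independence and a marginal lower bound give a deterministic FPTAS for spin systems of bounded degree. We remove the degree bound. More generally, we give an FPTAS for coupling-independent systems of bounded total interaction strength that satisfy a mild slack condition. Its exponent does not depend on the degree, the number of spins or any marginal lower bound. In particular, proper $q$-colourings of graphs of arbitrary maximum degree $\Delta\ge125$ can be counted in time $(nq/\varepsilon)^{O_\delta(1)}$ when $q\ge(1.809+\delta)\Delta$. The previous threshold for unbounded degree was $(2+\delta)\Delta$. The main step is to derive from coupling independence a zero-free region whose width is independent of the degree.

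## 1. Introduction

### 1.1 Previous results

A spin system is *$C$-coupling independent* if any two pinnings that differ at one vertex give conditional laws at Wasserstein distance $\mathcal W_1\le C$ in the Hamming metric. Pinnings may be infeasible, since weights inside the pinned set are ignored. The system is *permissive* if all these conditional laws exist. It is *$b$-marginally bounded* if every nonzero conditional marginal is at least $b$.

**Theorem A** (Chen, Feng, Guo, Zhang, Zou [1]). *Consider a $q$-spin system with interaction matrix $A_E$ and field $A_V$ on an $n$-vertex graph of maximum degree at most $\Delta$. Suppose it is permissive, $b$-marginally bounded and $C$-coupling independent. Then its partition function can be deterministically approximated to relative error $\varepsilon$ in time $(n/\varepsilon)^f$, where*
$$f=\Delta^{O(C(\log b^{-1}+\log C+\log\log\Delta))}\log q.$$

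For constant $q$ and $\Delta$, they deduce an FPTAS for colourings when $\Delta\ge125$ and $q\ge1.809\Delta$, and when $\Delta\ge3$ and $q\ge(11/6-\varepsilon_0)\Delta$, where $\varepsilon_0\approx10^{-5}$.

Shao and Shi [2] later derived zero-freeness from coupling independence for Potts and Holant models. They also report independent work of Liu, Wang, Yin, Yoshida, Yu and Zhang. The regions in [2] depend on $\Delta$.

For unbounded degree, Yin and Zhang [3] recently proved the following.

**Theorem B** ([3, Theorem 3]). *Consider a $q$-spin system whose fields $\lambda_u$ are probability vectors and whose edge weights $A_{vu}$ lie in $[0,1]$. Suppose that $\sum_u\sum_b\lambda_u(b)(1-A_{vu}(a,b))\le1/100$ for all $v,a$. Then its partition function can be deterministically approximated to relative error $\varepsilon$ with $\mathrm{poly}(n,q,1/\varepsilon)$ arithmetic operations and comparisons.*

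Combining this with model-specific zero-free regions, they obtain degree-free FPTASes for the hard-core and zero-field Ising models in the uniqueness regime, and for colourings with $q\ge(2+\delta)\Delta$. As in [3], our running times count arithmetic operations and comparisons.

### 1.2 New results

Let $V=[n]$ with $n\ge2$. Each vertex $v$ has a probability vector $\lambda_v$ on $[q]$. Each pair $u\ne v$ has weights $A_{uv}(a,b)=A_{vu}(b,a)\ge0$, which equal $1$ on non-edges.

We adjoin a *blank* spin $0$, with $\lambda_v(0)=0$ and $A_{uv}(0,\cdot)=1$, and put $Q=\{0,\dots,q\}$. A blank vertex behaves as a deleted vertex. For $\sigma\in Q^V$ and vectors $z_v\in\mathbb C^Q$, let
$$W(\sigma)=\prod_{u<v}A_{uv}(\sigma_u,\sigma_v),\qquad F_{v,a}(\sigma)=\prod_{u\ne v}A_{vu}(a,\sigma_u),\qquad Z(z)=\sum_{\sigma\in Q^V}W(\sigma)\prod_vz_v(\sigma_v).$$
Partial assignments are extended by blanks when substituted into $W$ or $F$. The partition function is $Z(\lambda)$.

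For a pinning $\tau\in Q^\Lambda$, let $\mu^\tau$ be the law on extensions $\sigma$ of $\tau$ that is proportional to
$$\prod_{v\notin\Lambda}\lambda_v(\sigma_v)\prod_{\{u,v\}\not\subseteq\Lambda}A_{uv}(\sigma_u,\sigma_v).$$

Put $M_{uv}=\max_{a,b\in Q}A_{uv}(a,b)\ge1$. Let $J_{uv}=J_{vu}$ be the larger of $\max_a\sum_b\lambda_v(b)|A_{uv}(a,b)-1|$ and the same quantity with $u,v$ exchanged. Set $J_{vv}=0$ and $J(v,U)=\sum_{u\in U}J_{vu}$.

For $K\ge2$, call the system **$K$-good** if the following hold.

- **(G1) Bounded strength.** $\sum_uJ_{uv}\le K$ and $\prod_{u\ne v}M_{uv}\le K$ for all $v$.
- **(G2) Slack.** $\sum_b\lambda_v(b)A_{vw}(b,a)F_{v,b}(\sigma)\ge1/K$ for all $v\neq w$, $a\in Q$ and $\sigma\in Q^V$.
- **(G3) Coupling independence.** $\mathcal W_1(\mu^\tau,\mu^{\tau'})\le K$ whenever $\tau,\tau'\in Q^\Lambda$ differ at one vertex.

By (G2) and greedy extension, every $\mu^\tau$ exists. For colourings we have $J_{uv}=1/q$ on edges and $M_{uv}=1$, and the sum in (G2) is at least $1-(\Delta+1)/q$.

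**Theorem 1.** *For every $K$ there is a deterministic algorithm that approximates the partition function of any $K$-good system to relative error $\varepsilon$ in time $(nq/\varepsilon)^{O_K(1)}$.*

**Corollary 2.** *Theorem A holds for all graphs, with an exponent that depends only on $q$, $b$ and $C$.*

**Corollary 3.** *Fix $\delta>0$. Proper $q$-colourings of graphs of maximum degree $\Delta$, where $q$ and $\Delta$ may grow with $n$, can be deterministically counted to relative error $\varepsilon$ in time $(nq/\varepsilon)^{O_\delta(1)}$ in each of these cases:*

1. *$\Delta\ge125$ and $q\ge(1.809+\delta)\Delta$;*
2. *$\Delta\ge3$ and $q\ge(11/6-\varepsilon_0)\Delta$, in which case the exponent is an absolute constant;*
3. *the graph is triangle-free, $\Delta\ge3$ and $q\ge(\alpha^*+\delta)\Delta$, where $\alpha^*=e^{1/\alpha^*}\approx1.763$.*

**Corollary 4.** *Suppose all edge weights are positive and $\sum_u\|\log A_{uv}\|_\infty\le\beta$ for all $v$. The fields are arbitrary. If the system is $C$-coupling independent for ordinary (non-blank) pinnings, it has an FPTAS with running time $(nq/\varepsilon)^{O_{\beta,C}(1)}$. This applies, with $C=1+1/\delta$, under the Dobrushin–Shlosman condition with gap $\delta$.*

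Our exponents are very large, and for small fixed $\Delta$ we do not improve the running time of Theorem A. We also do not reach the range above $(1+1/e)\Delta$ in which rapid mixing was recently shown [4].

The main technical result is the following. Let $\delta_0$ be the point mass at the blank. The *staircase* $\Gamma\subset[0,1]^L$ is the set of points $(0,\dots,0,t,1,\dots,1)$ with $t\in[0,1]$. It is a path from $\mathbf 0$ to $\mathbf 1$.

**Theorem 5.** *For every $K$ there are $L$ and $\rho>0$ with the following property. For any $K$-good system, one can compute in polynomial time a partition $V=S_1\cup\dots\cup S_L$ such that the polynomial*
$$P(t_1,\dots,t_L)=Z(z),\qquad z_v=(1-t_i)\delta_0+t_i\lambda_v\quad(v\in S_i),$$
*has no complex zero within $\ell_\infty$-distance $\rho$ of $\Gamma$.*

### 1.3 Method

The arguments of [1, 2] condition on a sphere with boundedly many vertices, which requires bounded degree. We instead split $V$ into boundedly many classes, each with small internal influence (§2). We then pin all vertices, one at a time.

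Under a complex perturbation, each pinning step has complex "probabilities", and their phases would accumulate. To prevent this, we give the pinned vertex a *twin*: an optional second spin with small complex activity. Antisymmetric twin activities leave the partition function unchanged, and we choose them to make the branching weights exactly real and positive. Small influence inside a class keeps these activities small (§4). Once everything is pinned, only a dilute gas remains (§3).

The twin construction is, to my knowledge, new. Section 2 adapts the shell-averaging idea of [1]. Partitions into sparse classes were used for sampling by Chen and Feng [5]. The passage from zero-freeness to an algorithm (§5) follows Barvinok [6] and Yin and Zhang [3].

Throughout §§2–5 the system is $K$-good, and constants in $\lesssim$ and $\asymp$ depend only on $K$.

## 2. Classes of small internal influence

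A *real field* is a family $z_v=(1-t_v)\delta_0+t_v\lambda_v$ with $t_v\in[0,1]$. Given such a field, define $\nu^\tau$ like $\mu^\tau$, with $z$ in place of $\lambda$, and put
$$\ell_u(\sigma)=\sum_bz_u(b)F_{u,b}(\sigma).$$
Condition (G2) still holds with $z$ in place of $\lambda$. We have $0\le F\le K$ and $1/K\le\ell_u\le K$. Given all other spins, an unpinned vertex $u$ takes the value $b$ with probability
$$z_u(b)F_{u,b}(\sigma)/\ell_u(\sigma)\le K^2z_u(b).\tag{1}$$

**Lemma 6.** *Let $\tau\in Q^\Lambda$, $U=V\setminus\Lambda$, $w\in\Lambda$ and $a\in Q$. Put $G(\sigma)=\prod_{u\in U}A_{wu}(a,\sigma_u)$, and let $\mu^{\tau;w,a}$ be the law proportional to $G\mu^\tau$.*

*(a) For every real field, $\nu^\tau(G)\asymp1$. Hence $\nu^\tau(F_{w,a})\asymp F_{w,a}(\tau)$.*

*(b) $\mathcal W_1(\mu^{\tau;w,a},\mu^\tau)\lesssim J(w,U)$.*

*(c) If $\tau'$ differs from $\tau$ only at $w$, the marginals on $U$ satisfy $\mathcal W_1(\mu_U^\tau,\mu_U^{\tau'})\lesssim J(w,U)$.*

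*Proof.* (a) We have $G\le K$. For the lower bound, reweight $\nu^\tau$ by the factors of $G$ one at a time. Just before the factor at $u$ is inserted, the conditional law of $\sigma_u$ is still (1). By (G2) and (1), this factor has mean at least
$$\max\{K^{-2},\,1-K^2J_{wu}\}\ge K^{-4K^2J_{wu}}.$$
Thus $\nu^\tau(G)\ge K^{-4K^3}$.

(b) Let $H$ be 1-Lipschitz and let $I\subseteq U$. By (1), $\mu^\tau(\sigma_I=y)\le\prod_{u\in I}K^2\lambda_u(y_u)$. Also $|\mu^{\tau\cup y}(H)-\mu^\tau(H)|\le K|I|$, by (G3) and because $\mu^\tau$ is a mixture of the laws $\mu^{\tau\cup y'}$. Expanding $G=\prod_u(1+(A_{wu}-1))$ gives
$$|\mathrm{Cov}_{\mu^\tau}(H,G)|\le K\sum_{I\subseteq U}|I|\prod_{u\in I}K^2J_{wu}\le K^3e^{K^3}J(w,U).$$
Divide by $\mu^\tau(G)$ and apply Kantorovich duality.

(c) Let $\tau^0$ be $\tau$ with $w$ made blank. On $U$, the law $\mu^\tau$ equals $\mu^{\tau^0;w,\tau_w}$, and likewise for $\tau'$. Apply (b) twice. ∎

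**Lemma 7.** *For every $\delta>0$ there is $L=L(K,\delta)$ and a polynomial-time computable partition of $V$ into $L$ classes with the following property. For every class $S$, every $v\in S$ and $a\in Q$, and every pinning $\tau$ on a set $\Lambda\supseteq S$,*
$$\sum_{w\in S\setminus\{v\}}\sum_b\lambda_w(b)\,\bigl|A_{vw}(a,b)\,\mu^{\tau;v,a}(F_{w,b})-\mu^\tau(F_{w,b})\bigr|\le\delta.\tag{2}$$

*Proof.* **The partition.** Let $R$ be a large integer and put $\Phi=(\mathrm{Id}+RJ)^{R+1}$. This matrix is symmetric and nonnegative, with row sums at most $D=(1+RK)^{R+1}$. Take $L=\lceil2D\rceil$ and start from any partition, allowing empty classes.

While some $v$ has total $\Phi$-weight at least $1$ to the other vertices of its class, move it to a class where this weight is at most $1/2$. The total weight inside classes is at most $nD$, and each move lowers it by at least $1/2$. So after $O(nD)$ moves,
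$$\sum_{w\in S\setminus\{v\}}\Phi_{vw}<1\qquad\text{for every class }S\text{ and every }v\in S.$$

**Shells.** Fix $S,v,a,\tau$. Define
$$O_0=S\setminus\{v\},\qquad O_{i+1}=O_i\cup\{u:J(u,O_i)\ge1/R\}.$$
Then $\mathbf 1_{O_{i+1}}\le(\mathrm{Id}+RJ)\mathbf 1_{O_i}$ entrywise, so $v\notin O_{R+1}$.

Couple $X\sim\mu^{\tau;v,a}$ and $Y\sim\mu^\tau$ optimally, and put $d_u=\Pr[X_u\ne Y_u]$. By Lemma 6(b), $\sum_ud_u\lesssim1$. Hence some $i\in[R]$ satisfies $\sum_{u\in O_{i+1}\setminus O_i}d_u\lesssim1/R$.

Keep $X$ and $Y$ outside $O_i\setminus\Lambda$, and resample them on $O_i\setminus\Lambda$ from an optimal coupling of their conditional laws. This preserves both marginal laws. Call the new disagreement probabilities $d'_u$. Lemma 6(b), (c) and the triangle inequality give
$$\sum_{u\in O_i}d'_u\lesssim J(v,O_i)+\sum_{u\notin O_i}d_uJ(u,O_i)\lesssim1/R.$$
The last step uses $J(u,O_i)\le K$ on $O_{i+1}\setminus O_i$, and $J(u,O_i)<1/R$ outside $O_{i+1}$.

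**The bound.** For the new coupling, telescoping the product $F_{w,b}$ gives
$$\mathbb E\sum_{w\in O_0}\sum_b\lambda_w(b)|F_{w,b}(X)-F_{w,b}(Y)|\le2K\sum_ud'_uJ(u,O_0)\lesssim1/R.$$
Here we used that outside $O_i\supseteq O_1$ we have $d'_u=d_u$ and $J(u,O_0)<1/R$.

Replacing $A_{vw}(a,b)$ by $1$ changes the left side of (2) by at most $KJ(v,O_0)\le K/R$. So that side is $\lesssim1/R$, and a large $R=R(K,\delta)$ suffices. ∎

## 3. Dilute gases

### 3.1 A general lemma

Give each vertex $v$ a finite set $\mathcal P_v$ of *particles*. A *configuration* $X$ is a set of particles with at most one at each vertex. Fix numbers $r_p\ge0$ with $\sum_{p\in\mathcal P_v}r_p\le1$, and write $r^T=\prod_{p\in T}r_p$.

For a function $G$ on configurations, define
$$D_TG(X)=\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}G(X\cup T'),\qquad\|G\|=\max_X\sum_Tr^T|D_TG(X)|.$$
Here $T$ ranges over configurations, including the empty one, on the vertices not occupied by $X$. Fixing the states of some vertices does not increase this norm. The Leibniz rule
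$$D_T(GH)(X)=\sum_{T'\subseteq T}D_{T'}G(X)\,D_{T\setminus T'}H(X\cup T')$$
shows that $\|GH\|\le\|G\|\|H\|$. A function $g$ of the state of a single vertex has
$$\|g\|=\max\Bigl\{\max_p|g(p)|,\ |g(\emptyset)|+\sum_pr_p|g(p)-g(\emptyset)|\Bigr\}.\tag{3}$$

The next lemma is an induction of the classical Kirkwood–Salzburg type.

**Lemma 8.** *Let $\omega$ be a function on configurations with $\omega(\emptyset)=1$. Suppose that $\omega(X\cup p)=\pi_p(X)\omega(X)$ for all $p\in\mathcal P_v$ and all $X$ on $V\setminus\{v\}$, where $\|\pi_p\|\le B$. If $|\zeta_p|\le r_p/(2B)$ for all $p$, then $\Xi=\sum_X\zeta^X\omega(X)$ is nonzero, and for $p\in\mathcal P_v$,*
$$\Bigl|\sum_{X\text{ on }V\setminus\{v\}}\zeta^X\omega(X\cup p)\Bigr|\le2\|\pi_p\|\,|\Xi|.$$

*Proof.* Let $\Xi_U$ be the sum restricted to configurations on $U$, and let $\langle\cdot\rangle_U$ be the corresponding normalised average. We prove by induction on $|U|$ that

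- $\Xi_U\ne0$, and $|\Xi_{U\setminus\{v\}}|\le2|\Xi_U|$ for $v\in U$;
- $|\langle G\rangle_U|\le\|G\|$ for all $G$.

The case $U=\emptyset$ is clear. For $v\in U$ we have
$$\Xi_U/\Xi_{U\setminus\{v\}}=1+\sum_{p\in\mathcal P_v}\zeta_p\langle\pi_p\rangle_{U\setminus\{v\}}.$$
The sum has modulus at most $1/2$, which proves the first claim.

Let $T=\{p_1,\dots,p_k\}$ be a nonempty configuration on $U$, and let $U'$ be $U$ minus the vertices of $T$. Then
$$\langle\mathbf 1_{T\subseteq X}\rangle_U=\zeta^T\,\frac{\Xi_{U'}}{\Xi_U}\Bigl\langle\prod_{i=1}^k\pi_{p_i}(X\cup\{p_1,\dots,p_{i-1}\})\Bigr\rangle_{U'}.$$
Its modulus is at most $|\zeta^T|(2B)^k\le r^T$. Since $G(X)=\sum_{T\subseteq X}D_TG(\emptyset)$, the second claim follows.

Finally, the sum in the lemma equals $\Xi_{V\setminus\{v\}}\langle\pi_p\rangle_{V\setminus\{v\}}$. ∎

### 3.2 Twins and marks

Fix a real field $z$ and put $\bar\lambda_v=\lambda_v+\delta_0$, so that $z_v\le\bar\lambda_v$. We use two kinds of particle at each vertex $v$:

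- a *twin* $(v,a)$ for each $a\in Q$, with activity $\zeta=\bar\lambda_v(a)h_v(a)$;
- one *mark*, with activity $\zeta=\eta_v$.

Here $h$ and $\eta$ are complex variables. Marks will encode a complex perturbation of the weight of the blank.

For a configuration $X$, let $I$ be its set of twinned vertices and $N$ its set of marked vertices. Let $y\in Q^V$ list the twin spins, with blanks outside $I$. Write $\sigma\vee y$ for the coordinatewise maximum in $Q=\{0,\dots,q\}$. Write $\xi\setminus U$ for the assignment $\xi$ with $U$ made blank, and put $N_{>u}=\{w\in N:w>u\}$. For $\sigma\in Q^V$, define
$$\tilde\ell_u(X)=\ell_u\bigl((\sigma\vee y)\setminus N_{>u}\bigr),\qquad\omega_\sigma(X)=W(y)\prod_{v\in I}F_{v,y_v}(\sigma)\prod_{u\in N}\frac1{\tilde\ell_u(X)},$$
$$\Xi_\sigma=\sum_X\zeta^X\omega_\sigma(X),\qquad\Xi_\sigma^{v,a}=\sum_{X\text{ on }V\setminus\{v\}}\zeta^X\omega_\sigma(X\cup(v,a)).$$

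**Swap symmetry.** *If $w\in I$, then $W(\sigma)\omega_\sigma(X)$ is unchanged when $\sigma_w$ and $y_w$ are exchanged.* Indeed, each of these two spins interacts exactly once with every spin and twin at the other vertices, and $\sigma\vee y$ does not change.

**Lemma 9.** *There are $r_0\in(0,1]$ and $B\ge1$, depending only on $K$, such that for all $\sigma,v,a$ and all $\|(h,\eta)\|_\infty\le r_0$,*
$$\Xi_\sigma\ne0,\qquad|\Xi_\sigma^{v,a}|\le B\,F_{v,a}(\sigma)\,|\Xi_\sigma|.$$

*Proof.* Take $r_p=\theta\bar\lambda_v(a)$ for the twin $(v,a)$ and $r_p=\theta$ for a mark, where $\theta\le1/3$.

We first bound $\|1/\tilde\ell_u\|$. Write
$$\tilde\ell_u=\sum_bz_u(b)\prod_{w\ne u}g_{w,b},$$
where $g_{w,b}$ depends only on the state of $w$. Its value is $\alpha:=A_{uw}(b,\sigma_w)$ at the empty state, $\alpha$ or $A_{uw}(b,a)$ at the twin $(w,a)$, and $\alpha$ or $1$ at the mark. By (3),
$$\|g_{w,b}\|\le\max\{M_{uw},\ \alpha+|\alpha-1|+J_{uw}\}\le M_{uw}^2e^{J_{uw}}.$$
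So any product of these factors over distinct $w$ has norm at most $B_0=K^2e^K$, and so does $\tilde\ell_u$.

This bound holds at $\theta=1/3$. For smaller $\theta$, the terms with $T\ne\emptyset$ in the norm of $\tilde\ell_u$ therefore sum to at most $3\theta B_0$. Fix $\theta=1/(6KB_0)$. Since $\tilde\ell_u$ takes values in $[1/K,K]$, we get $\|1-\tilde\ell_u/K\|\le1-1/(2K^2)$. The geometric series gives $\|1/\tilde\ell_u\|\le2K$.

Adding a particle $p$ at $v$ changes only the factors $g_{v,b}$. Hence $\|\tilde\ell_u(\cdot\cup p)-\tilde\ell_u\|\le2B_0J_{uv}$, as functions of configurations on $V\setminus\{v\}$. It follows that
$$E_p(X):=\prod_{u\in N}\frac{\tilde\ell_u(X)}{\tilde\ell_u(X\cup p)}=\prod_{u\ne v}\Bigl(1+\mathbf 1_{u\in N}\frac{\tilde\ell_u(X)-\tilde\ell_u(X\cup p)}{\tilde\ell_u(X\cup p)}\Bigr)$$
has norm at most $\prod_u(1+4KB_0J_{uv})\lesssim1$.

For the mark at $v$, the insertion ratio is $\pi_p=E_p/\tilde\ell_v$. For the twin $(v,a)$, it is $\pi_p=F_{v,a}(\sigma)F_{v,a}(y)E_p$, and (3) gives $\|F_{v,a}(y)\|\le Ke^K$. Thus $\|\pi_p\|\lesssim1$ for all $p$, and $\|\pi_{(v,a)}\|\lesssim F_{v,a}(\sigma)$. Apply Lemma 8. ∎

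## 4. Proof of Theorem 5

### 4.1 Notation and constants

Fix an order of the vertices and a real field $z$. Call $x\in Q^{[j]}$ *admissible* if $W(x)>0$. For such an $x$, and for $h$ supported on $[j]$, put
$$\mathcal Z(x;h,\eta)=\sum_{\sigma\supseteq x}W(\sigma)\,\Xi_\sigma\prod_{u>j}z_u(\sigma_u).$$
For $v\le j$, define $\mathcal Z^{v,a}$ in the same way with $\Xi^{v,a}_\sigma$ in place of $\Xi_\sigma$. Put $\mathcal R^{v,a}=\mathcal Z^{v,a}/\mathcal Z$. At the origin, $\mathcal Z(x;0,0)>0$ and
$$g^{v,a}(x):=\mathcal R^{v,a}(x;0,0)=\nu^x(F_{v,a}).$$

Suppose $j<n$, and let $w=j+1$. Write $xc$ for the extension of $x$ by the spin $c$ at $w$. Put
$$m_c=\nu^x(\sigma_w=c),\qquad Q_x=\{c:m_c>0\}=\{c:z_w(c)W(xc)>0\}.$$
We have $m_a=z_w(a)\,\nu^{x0}(F_{w,a})/\nu^{x0}(\ell_w)$. By Lemma 6(a), both $m_a$ and $z_w(a)g^{w,a}(xc)$ are $\asymp z_w(a)F_{w,a}(x)$. So there is $\gamma=\gamma(K)\ge1$ such that
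$$m_a/\gamma\le z_w(a)\,g^{w,a}(xc)\le\gamma m_a\qquad(a,c\in Q_x).\tag{4}$$
The constant $\gamma$ does not depend on the order or on $z$.

Now apply Lemma 7 with $\delta=1/(24\gamma^2)$. Number the vertices so that the classes are intervals $S_i=(j_{i-1},j_i]$, with $j_0=0$ and $j_L=n$. Fix $k\in[L+1]$ and a real field with $z_v=\lambda_v$ on every class $S_i$ with $i>k$.

Say that **$\mathsf P_j$ holds at $(h,\eta)$** if, for all admissible $x\in Q^{[j]}$, all $v\le j$ and all $a\in Q$,
$$\mathcal Z(x;h,\eta)\ne0\qquad\text{and}\qquad|\mathcal R^{v,a}(x;h,\eta)|\le B\,g^{v,a}(x).$$
By Lemma 9, $\mathsf P_n$ holds on the closed polydisc of radius $r_0$.

### 4.2 Unpinning one class

**Proposition 10.** *Let $k\le i\le L$ and $0<r\le1$. If $\mathsf P_{j_i}$ holds on the closed polydisc of radius $r$, then $\mathsf P_{j_{i-1}}$ holds on the closed polydisc of radius $r'=\delta^2r^3/(8B^2)$.*

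*Proof.* Put $S=S_i$, $s=\delta r^2/(4B)$ and $\kappa=2\delta s$. Then $r'\le s\le r/2$ and $\kappa\le1/(12\gamma^2)$.

For $j_{i-1}\le j\le j_i$, let $\mathcal D_j$ be the set of $(h,\eta)$ such that:

- $h$ is supported on $[j]$;
- the coordinates of $h$ on $S$ have modulus at most $s$;
- all other coordinates of $(h,\eta)$ have modulus at most $r'$.

We prove by downward induction on $j$ that $\mathsf P_j$ holds on $\mathcal D_j$, together with the sharper estimate
$$|\mathcal R^{v,a}(x;h,\eta)-g^{v,a}(x)|\le\kappa\,g^{v,a}(x)\qquad\text{whenever }v\in S\cap[j]\text{ and }h_v=0.\tag{5}$$
The case $j=j_{i-1}$ is the proposition.

**Base case $j=j_i$.** Only (5) needs proof. If $g^{v,a}(x)=0$, it follows from $\mathsf P_j$. Otherwise $\phi=\mathcal R^{v,a}/g^{v,a}$ is analytic and bounded by $B$ on the polydisc of radius $r$, and $\phi(0)=1$. By Cauchy's estimate, its homogeneous part of degree $d$ has modulus at most $B(\|\xi\|_\infty/r)^d$ at a point $\xi$.

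Since $i\ge k$, we have $\nu^x=\mu^x$. For $w\in S\setminus\{v\}$, differentiating at the origin gives
$$\frac{\partial\phi}{\partial h_w(b)}=\bar\lambda_w(b)\bigl(A_{vw}(a,b)\,\mu^{x;v,a}(F_{w,b})-\mu^x(F_{w,b})\bigr),$$
which vanishes for $b=0$. At a point of $\mathcal D_j$ with $h_v=0$, the contributions to $|\phi-1|$ are therefore:

- at most $\delta s$ from the linear terms in $h$ on $S$, by (2);
- at most $Br'/r=\delta s/2$ from the other linear terms;
- at most $2B(s/r)^2=\delta s/2$ from the higher-order terms.

Their sum is $\kappa$, which proves (5).

**Inductive step.** Assume the claims for $j+1$, and let $w=j+1\in S$. Fix an admissible $x\in Q^{[j]}$ and $(h,\eta)\in\mathcal D_j$. In particular $h_w=0$. For $a,c\in Q_x$, write
$$U_c=\mathcal Z(xc;h,\eta),\qquad T_{ca}=\mathcal Z^{w,a}(xc;h,\eta),\qquad g_{ca}=g^{w,a}(xc)>0.$$
By induction, $U_c\ne0$ and $T_{ca}=U_cg_{ca}(1+e_{ca})$ with $|e_{ca}|\le\kappa$. By swap symmetry, $T_{ca}=T_{ac}$.

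*Step 1: the branching weights are nearly real.* Let $u_c=U_c/\mathcal Z(xc;0,0)$. Dividing $T_{ca}=T_{ac}$ by the same identity at the origin gives
$$u_c(1+e_{ca})=u_a(1+e_{ac}).$$
Hence $|u_a/u_c-1|\le3\kappa$.

Write $\mathcal Z=\mathcal Z(x;h,\eta)$. Spins outside $Q_x$ contribute nothing to this sum, so for each $c\in Q_x$,
$$\mathcal Z=\sum_{a\in Q_x}z_w(a)U_a=\mathcal Z(x;0,0)\sum_{a\in Q_x}m_au_a=\mathcal Z(x;0,0)\,u_c(1+d_c),$$
where $|d_c|\le3\kappa<1$. In particular $\mathcal Z\ne0$.

The complex weights $p_c=z_w(c)U_c/\mathcal Z$ satisfy $\sum_cp_c=1$ and $p_c(1+d_c)=m_c$. Therefore $\sum_cp_cd_c=0$.

*Step 2: a linear system.* Define an operator on $\mathbb C^{Q_x}$ by
$$(\mathcal Lf)_c=\sum_{a\in Q_x}z_w(a)\frac{T_{ca}}{U_c}(f_c-f_a).$$
Symmetry of $T$ gives $\sum_cp_c(\mathcal Lf)_c=0$ for every $f$.

Suppose $\sum_cm_cf_c=0$. Choose $c$ maximising $|f_c|$, and multiply $f$ by a phase so that $f_c=\|f\|_\infty$. Every $\operatorname{Re}(f_c-f_a)$ is then nonnegative, so (4) gives
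$$\operatorname{Re}\sum_az_w(a)g_{ca}(f_c-f_a)\ge\frac1\gamma\sum_am_a\operatorname{Re}(f_c-f_a)=\frac{\|f\|_\infty}\gamma.$$
Inserting the factors $1+e_{ca}$ changes the sum by at most $2\gamma\kappa\|f\|_\infty\le\|f\|_\infty/(2\gamma)$. Thus $\|f\|_\infty\le2\gamma\|\mathcal Lf\|_\infty$.

So $\mathcal L$ maps the hyperplane $\{\sum_cm_cf_c=0\}$ injectively into the hyperplane $\{\sum_cp_cf_c=0\}$. The dimensions agree, so the map is onto. Hence there is $f$ with
$$\mathcal Lf=d,\qquad\|f\|_\infty\le6\gamma\kappa.$$

*Step 3: twins make the weights exactly real.* For $c\in Q_x$, extend $h$ to $h^c$ by setting
$$h^c_w(a)=\frac{z_w(a)}{\bar\lambda_w(a)}(f_c-f_a)\quad(a\in Q_x),\qquad h_w^c(a)=0\quad(a\notin Q_x).$$
Then $|h_w^c(a)|\le12\gamma\kappa=24\gamma\delta s\le s$, so $(h^c,\eta)\in\mathcal D_{j+1}$. By construction,
$$z_w(c)\,\mathcal Z(xc;h^c,\eta)=z_w(c)U_c\bigl(1+(\mathcal Lf)_c\bigr)=m_c\mathcal Z.\tag{6}$$

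Moreover, for every $v\le j$ and $b\in Q$,
$$\sum_{c\in Q_x}z_w(c)\,\mathcal Z^{v,b}(xc;h^c,\eta)=\mathcal Z^{v,b}(x;h,\eta).\tag{7}$$
Indeed, the terms with no twin at $w$ give the right side. A term with spin $c$ and twin $a$ at $w$ carries the antisymmetric coefficient $z_w(c)z_w(a)(f_c-f_a)$. These terms cancel by swap symmetry.

Combining (6) and (7), and using the law of total expectation for $g$, we obtain
$$\mathcal R^{v,b}(x;h,\eta)=\sum_{c\in Q_x}m_c\,\mathcal R^{v,b}(xc;h^c,\eta),\qquad g^{v,b}(x)=\sum_{c\in Q_x}m_c\,g^{v,b}(xc).$$
Both are averages with the same probability vector $m$. So the bound in $\mathsf P_{j+1}$ and the estimate (5) pass from $j+1$ to $j$ with no loss. ∎

### 4.3 Conclusion

Apply Proposition 10 for $i=L,L-1,\dots,k$. This gives a radius $r=r(K)\in(0,1]$, valid for every $k$, on which $\mathsf P_{j_{k-1}}$ holds.

Let $V_0=[j_{k-1}]$, and let $x$ be the all-blank assignment on $V_0$. Take $h$ supported on $V_0$ and $\eta$ supported off $V_0$. We claim that $\mathcal Z(x;h,\eta)=Z(z')$, where
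$$z'_v=\delta_0+\bar\lambda_vh_v\quad(v\in V_0),\qquad z'_v=z_v+\eta_v\delta_0\quad(v\notin V_0).\tag{8}$$

To see this, put $\xi=\sigma\vee y$. The non-blank vertices of $\sigma$ and of $y$ are disjoint, so
$$W(\sigma)\omega_\sigma(X)=\frac{W(\xi)}{\prod_{u\in N}\ell_u(\xi\setminus N_{>u})}=W(\xi\setminus N)\prod_{u\in N}\frac{F_{u,\xi_u}(\xi\setminus N_{>u})}{\ell_u(\xi\setminus N_{>u})}.$$
Sum over $\xi_u$ with weights $z_u$, taking $u\in N$ in decreasing order. Each quotient sums to $1$. What remains is the weight of an assignment in which each marked vertex $u$ is blank with weight $\eta_u$. This proves the claim. Hence $Z(z')\ne0$ whenever $\|(h,\eta)\|_\infty\le r$.

Set $\rho=r^2/100$, and let $t\in\mathbb C^L$ be within $\rho$ of a point $t^*\in\Gamma$. Let $z$ be the real field given by $t^*$. Let $k$ be the least index with $t_k^*>r/4$, or $L+1$ if there is none. Then $t_i^*=1$ for $i>k$, as required. For $v\in S_i$, the field $(1-t_i)\delta_0+t_i\lambda_v$ equals
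$$(1-t_i)\Bigl(\delta_0+\frac{t_i}{1-t_i}\lambda_v\Bigr)\quad\text{if }i<k,\qquad\frac{t_i}{t_i^*}\Bigl(z_v+\frac{t_i^*-t_i}{t_i}\delta_0\Bigr)\quad\text{if }i\ge k.$$
The prefactors are nonzero, and the inner fractions have modulus at most $r$. So $P(t)$ is a nonzero multiple of some $Z(z')$ of the form (8). This proves Theorem 5. ∎

## 5. Proof of Theorem 1

**Lemma 11.** *Fix $\alpha,\rho\in(0,1]$. Let $p$ be a polynomial of degree at most $D$ that is positive on $[0,1]$ and has no zero within distance $\rho$ of $[0,1]$. Then $\log p(1)$ can be computed to additive error $\varepsilon$ in time $(D/\varepsilon)^{O(1)}$ from values of $\log p$ on $[0,\alpha]$ given to additive error $(\varepsilon/D)^{O(1)}$. The constants depend only on $\alpha$ and $\rho$.*

*Proof.* Let $f=\log p$. Factoring $p$ shows that $|f'|\le2D/\rho$ within distance $\rho/2$ of $[0,1]$. So $|f-f(\xi_0)|\le D$ on the disc of radius $\rho/2$ about any $\xi_0\in[0,1]$.

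Fix a positive rational $d\le\min\{\alpha,\rho/60\}$. The degree-$m$ Taylor polynomial of $f$ at $\xi_0$ has error at most $D\,30^{-m}$ on $[\xi_0-d,\xi_0+d]$.

Interpolate $f$ at the nodes $\xi_0-jd/m$ for $0\le j\le m$, using values with error at most $\varepsilon'$. On $[\xi_0,\xi_0+d]$, the absolute values of the Lagrange basis polynomials sum to at most
$$\sum_{j=0}^m\frac{(2m)^m}{j!\,(m-j)!}\le(4e)^m\le11^m.$$
The error on that interval is therefore at most $(1+11^m)D\,30^{-m}+11^m\varepsilon'$. This is at most $\varepsilon$ for some $m=O(\log(D/\varepsilon))$ and $\varepsilon'=(\varepsilon/D)^{O(1)}$.

Thus evaluation on $[0,\xi_0+d]$ reduces to evaluation on $[0,\xi_0]$, for $\xi_0\ge\alpha$. Apply this reduction at most $\lceil1/d\rceil$ times. ∎

**Stage 1: low density.** We show that for some $\alpha=\alpha(K)>0$, the value $Z(z)$ has an FPTAS for all real fields with every $t_v\le\alpha$.

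Let $p(s)$ be the partition function with field $z$ and weights
$$A_{uv}^{(s)}=\min\{A_{uv},1\}+s\max\{A_{uv}-1,0\}.$$
Then $p(1)=Z(z)$, $\deg p\le n^2$, and $p>0$ on $[0,1]$.

For complex $|s|\le2$ we have $|A_{uv}^{(s)}|\le M_{uv}^2$ and $|A_{uv}^{(s)}-1|\le2|A_{uv}-1|$. Use particles $(v,a)$ for $a\in[q]$, with $r_{(v,a)}=\lambda_v(a)$ and activities $\lambda_v(a)t_v/(1-t_v)$. By (3), the insertion ratios have norm at most $K^2e^{2K}$. For small $\alpha$, Lemma 8 therefore gives $p(s)\ne0$ on $|s|\le2$.

For $s\in[0,\alpha]$, divide $A_{uv}^{(s)}$ by $1+s(M_{uv}-1)$. This rescales $p(s)$ by a known factor. The new weights $\tilde A$ lie in $[0,1]$ and satisfy $1-\tilde A_{uv}\le s(M_{uv}-1)+|A_{uv}-1|$. By (G1),
$$\sum_u\sum_{b\in Q}z_u(b)\bigl(1-\tilde A_{vu}(a,b)\bigr)\le2\alpha K\le1/100$$
for small $\alpha$. So Theorem B, applied with spin set $Q$, approximates $p$ on $[0,\alpha]$. Lemma 11 then approximates $p(1)$.

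**Stage 2: along the staircase.** Take $L$, $\rho$ and $P$ from Theorem 5. Parametrise $\Gamma$ by
$$\Gamma_i(\xi)=\min\{1,\max\{0,L\xi-L+i\}\},\qquad\xi\in[0,1].$$
Let $\psi$ be its coordinatewise Bernstein approximation, of a constant degree large enough that $\|\psi-\Gamma\|_\infty\le\rho/2$ on $[0,1]$. Then $\psi(0)=\mathbf 0$, $\psi(1)=\mathbf 1$ and $\psi([0,1])\subseteq[0,1]^L$.

The map $\psi$ depends only on $K$. By uniform continuity and Theorem 5, the polynomial $P\circ\psi$ has no zero within some distance $\rho'(K)>0$ of $[0,1]$. It has degree $O_K(n)$ and is positive on $[0,1]$.

For some $\alpha'(K)>0$, the map $\psi$ sends $[0,\alpha']$ into $[0,\alpha]^L$. So Stage 1 approximates $P\circ\psi$ on $[0,\alpha']$. Lemma 11 now approximates $P(\psi(1))=Z(\lambda)$ in time $(nq/\varepsilon)^{O_K(1)}$. ∎

## 6. Applications

We use the following comparison lemma from [1, §5].

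**Lemma C.** *Let the Markov chains $P,P'$ on a finite metric space $(\Omega,d)$ have stationary laws $\mu,\mu'$. Suppose that $P'$ contracts the Wasserstein distance $\mathcal W_d$ by a factor $1-c$, and that $\mathcal W_d(P(X,\cdot),P'(X,\cdot))\le a$ for all $X\in\operatorname{supp}\mu$. Then $\mathcal W_d(\mu,\mu')\le a/c$.*

### Proof of Corollary 4

Replace $A_{uv}(a,b)$ by
$$\frac{A_{uv}(a,b)A_{uv}(1,1)}{A_{uv}(a,1)A_{uv}(1,b)},$$
absorb the one-variable factors into the fields, and normalise the fields. The conditional laws are unchanged, and the partition function changes by a known factor.

Spin $1$ now interacts exactly like the blank, so (G3) holds with constant $C+1$. The new weights satisfy $\sum_u\|\log A_{uv}\|_\infty\le4\beta$, which gives (G1) and (G2) with constant $e^{8\beta}$. Apply Theorem 1.

The Dobrushin–Shlosman condition says that changing one spin changes the single-site conditional laws of the other vertices by total variation distances whose worst-case values sum to at most $1-\delta$. By path coupling, Glauber dynamics on $n'$ free vertices then contracts by $1-\delta/n'$. Changing one pinned spin moves its one-step law by at most $1/n'$ in $\mathcal W_1$. Lemma C gives $C\le1+1/\delta$. ∎

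### Proof of Corollary 2

Let $\Delta$ be the maximum degree, attained at a vertex $v$. If $\Delta\le\max\{3,q,C/b\}$, use Theorem A. Assume otherwise, and let $Q^+=\{a:A_V(a)>0\}$.

Pin the neighbours of $v$ so that all $q$ spins appear. Permissiveness gives a spin $o\in Q^+$ with $A_E(o,c)>0$ for every $c$.

Next, $A_E(a,c)>0$ for all $a,c\in Q^+$. To see this, suppose $A_E(a,c)=0$. When $v$ is pinned to $a$, no neighbour takes spin $c$. When $v$ is pinned to $o$, each neighbour takes spin $c$ with positive probability, because all other vertices may take $o$. That probability is then at least $b$. Hence $C\ge b\Delta$, a contradiction.

Now pin all neighbours of $v$ to a spin $c\in Q^+$. For $a\in Q^+$, the marginal bound gives
$$b\le\frac{A_V(a)}{A_V(o)}\Bigl(\frac{A_E(a,c)}{A_E(o,c)}\Bigr)^{\Delta}\le\frac1b.$$
Dividing by the same expression with $c=o$ shows that
$$\Bigl|\log\frac{A_E(a,c)A_E(o,o)}{A_E(a,o)A_E(o,c)}\Bigr|\le\frac{2\log(1/b)}\Delta.$$
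Restrict the spins to $Q^+$, take this cross-ratio as the interaction, and absorb the remaining factors into the fields. Corollary 4 applies with $\beta=2\log(1/b)$. ∎

### Proof of Corollary 3

We may assume $\delta<1/2$. Take $\lambda_v$ uniform, so that the number of colourings is $q^nZ(\lambda)$. In all three cases, (G1) and (G2) hold with $K=5$.

It remains to prove (G3) with a constant independent of $q$ and $\Delta$. The bound proved in [1] is $\mathrm{poly}(q\Delta)$, which does not suffice. Any pinning, with or without blanks, leaves a list-colouring instance on the graph $G'$ of free vertices, with lists satisfying
$$|\mathsf L(u)|\ge\deg_{G'}(u)+q-\Delta.\tag{9}$$

**Case 3.** List colourings of triangle-free graphs with $|\mathsf L(u)|-\deg(u)\ge(\alpha^*+\delta-1)\Delta$ are $O(1/\delta)$-coupling independent. This is [5, Lemma 49], based on work of Feng, Guo, Yin and Zhang.

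To compare two pinnings that differ at $v$, unpin $v$ and give it the list $Q$, treating $0$ as a colour in no other list. The cited result applies to this instance and gives (G3).

**Cases 1 and 2.** Take $\delta=0.02$ in Case 2, so that $q\ge(1.809+\delta)\Delta$ in both cases. If $q$ is below a constant $q_0(\delta)$, then $\Delta$ is bounded too, and the colouring results of [1] apply. So we may assume that
$$D:=\lfloor q/1.809\rfloor\ge125,\qquad m:=D-\Delta\ge\delta q/6.$$

We use the flip dynamics of Carlson and Vigoda [7]. It acts on list labellings, proper or not, of an $n'$-vertex graph. A Kempe component of size $j$, whose two colours lie in all its lists, is flipped with probability $P_j/(n'q)$. Here $P_1=1$, $P_j\le1$, and $P_j=0$ for $j\ge7$. The uniform law on proper list colourings is stationary.

Their metric $d_{\mathsf L}$ is a shortest-path metric on list labellings. Two labellings that differ at one vertex are joined by an edge of length in $[1/2,1]$. This length is determined by the graph, $D$ and the two labellings. We need only the following weak form of their contraction theorem [7, §4.5].

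> Suppose $D\ge125$, $q\ge1.809D$, the maximum degree is at most $D$, and the lists $\mathsf L(u)\subseteq[q]$ satisfy $|\mathsf L(u)|\ge\deg(u)+q-D$. Then one step from two labellings that differ at one vertex can be coupled without increasing the expected distance $d_{\mathsf L}$.

*Spare colours give contraction.* Let $\mathsf L$ satisfy (9), and let $X,Y$ differ only at $u$. At least $q-\Delta-2\ge m$ colours of $\mathsf L(u)$ appear in neither labelling on $u$ or its neighbours. Delete $m$ of them from $\mathsf L(u)$ to obtain lists $\mathsf L^-$. The quoted result applies to $\mathsf L^-$. Moreover $d_{\mathsf L}\le d_{\mathsf L^-}$, with equality at $(X,Y)$.

From $X$ and from $Y$, the $\mathsf L$-dynamics has exactly $m$ more moves than the $\mathsf L^-$-dynamics. Each recolours $u$ alone with a deleted colour and has probability $1/(n'q)$. Couple the $\tfrac12$-lazy $\mathsf L$-chains as follows:

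- with probability $1/2$, use the coupling for $\mathsf L^-$;
- with total probability $m/(2n'q)$, make the same extra move in both chains, so that they coalesce;
- otherwise, hold both.

By path coupling, the lazy chain contracts $d_{\mathsf L}$ by the factor $1-m/(2n'q)$.

*Comparing pinnings.* Let $\mathsf L$ come from a pinning with $v$ blank, and let $\mathsf L_c$ come from the same pinning with $v$ coloured $c$. At a proper $\mathsf L_c$-colouring $X$, the two dynamics differ only on components that contain a neighbour $u$ of $v$ and have colours $\{X_u,c\}$. There are at most $\Delta$ of these, and each flip changes at most six vertices. So the lazy one-step laws are at distance at most $3\Delta/(n'q)\le3/n'$.

By Lemma C, the stationary laws are at $d_{\mathsf L}$-distance at most $6q/m$. Their Hamming Wasserstein distance is therefore at most $12q/m\le72/\delta$. Comparing two colours through the blank gives (G3) with constant $1+144/\delta$. Theorem 1 completes the proof. ∎
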